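# The sharp range of spatial exponents in the inhomogeneous Strichartz estimate in dimensions $n\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge 4$ we determine, up to the boundary, the pairs $(r,\tilde r)$ for which the inhomogeneous Strichartz estimate for the Schrödinger equation holds with some time exponents. The region is strictly larger than the sufficient region of Foschi and Vilela, and strictly smaller than the region allowed by the known necessary conditions. For $n=3$ we improve both bounds.

## 1. Introduction

Let $n\ge3$ and $\mathcal DF(t)=\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds$. It is an open problem (see [5, 10, 1]) to find the exponents in $[1,\infty]$ for which
$$\|\mathcal DF\|_{L^q_tL^r_x(\mathbb R\times\mathbb R^n)}\le C\|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x(\mathbb R\times\mathbb R^n)}.\tag{1.1}$$
Let $\mathcal R_n$ be the set of points $(1/r,1/\tilde r)$ for which (1.1) holds with some $q,\tilde q$. By duality, $\mathcal R_n$ is symmetric.

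### Previous results

Estimate (1.1) holds for admissible pairs (Keel–Tao [9]). The best known range is due to Foschi [5] and Vilela [13]. It is necessary that
$$\frac1q+\frac1{\tilde q}=\frac n2\Big(1-\frac1r-\frac1{\tilde r}\Big)\le1\tag{1.2}$$
and that both pairs be *acceptable*. The pair $(q,r)$ is acceptable if $\frac1q<n(\frac12-\frac1r)$ or $(q,r)=(\infty,2)$. Thus $\mathcal R_n$ lies in the triangle
$$\mathcal T_n=\Big\{\tfrac1r\le\tfrac12,\quad \tfrac1{\tilde r}\le\tfrac12,\quad \tfrac1r+\tfrac1{\tilde r}\ge1-\tfrac2n\Big\}.$$
Foschi and Vilela proved (1.1) for acceptable pairs satisfying (1.2) and
$$\frac1q+\frac1{\tilde q}<1,\qquad\frac{n-2}r<\frac n{\tilde r},\qquad\frac{n-2}{\tilde r}<\frac nr.\tag{1.3}$$
They also treated boundary cases. Koh and Seo [10] added two corner points, and Bez, Cunanan and Lee [1] proved weak-type estimates in critical cases.

In the other direction, $|1/r-1/\tilde r|\le1/n$ is necessary. Further necessary conditions involving the time exponents appear in [5, 13, 10]. To my knowledge, no point of the open gap between these two regions of the $(1/r,1/\tilde r)$ plane had been decided.

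### New results

Let $\mathcal P_n$ be the pentagon consisting of the points of $\mathcal T_n$ with
$$\frac{2n-1}r-\frac{2n}{\tilde r}\le\frac32,\qquad\frac{2n-1}{\tilde r}-\frac{2n}r\le\frac32 .$$

**Theorem 1.** *For $n\ge3$ we have $\mathcal R_n\subset\mathcal P_n$. For $n\ge4$, $\mathcal R_n$ contains the interior of $\mathcal P_n$, so $\overline{\mathcal R_n}=\mathcal P_n$.*

To describe the time exponents, put
$$\sigma=\frac12-\frac1r,\qquad\delta=1-n\Big(\frac1r-\frac1{\tilde r}\Big),\qquad\gamma=\frac1{\tilde q}-\frac12 .$$
For $r<\tilde r$, the spatial condition in (1.3) is $\delta>2\sigma$, and the known necessary condition is $\delta\ge0$. The new edge of $\mathcal P_n$ is $\delta=\sigma/2$.

**Theorem 2.** *(i) If $n\ge3$ and (1.1) holds, then*
$$\delta\ge\frac\sigma2,\qquad\delta+\frac\gamma2\ge\sigma,\qquad\delta+\gamma\ge\sigma.\tag{1.4}$$
*(ii) Let $n\ge4$, $2<r<\tilde r<\infty$ and $1<q,\tilde q<\infty$. Suppose that both pairs are acceptable, that (1.2) holds with $\frac1q+\frac1{\tilde q}<1$, and that $\frac1q>\frac{n+1}2\sigma$. If all three inequalities in (1.4) hold strictly, then (1.1) holds.*

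*(iii) Statement (ii) also holds for $n=3$ if, in addition, $r<3$ and $\delta>\sigma$.*

For example, take $r=5/2$. When $n=4$, the upper threshold for $\tilde r$ was known to lie in $[5,20/3]$, and it equals $80/13$. When $n=3$, it was known to lie in $[15/2,15]$. Parts (i) and (iii), the latter with $\tilde q=2$, place it in $[10,12]$.

We do not decide the points on the new edges or find the exact region for $n=3$. Nor do we classify the time exponents with $\frac1q\le\frac{n+1}2\sigma$.

### Method

Our scheme resembles that of Chen and Sun [4]: take weak norms one variable at a time, prove a geometric inequality over a range of exponents, and recover strong estimates afterwards. We prove a local form of (1.1) with their *iterated weak norm* on the right (Proposition 10). This reduces the problem to sets described by two numbers, the measure of the time support and the measure of the spatial slices.

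Our kernel oscillates, so the inequality for such sets needs two further steps. Section 4 bounds a free wave by the $L^2$ norm of its smoothed density. Section 5 gives sharp bounds for that density, using the fact that it is a positive superposition of lines. The matching counterexample in Section 2 was suggested by the train-track examples for the distance problem [8, 7].

### Notation

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and
$$m=\tfrac{n+1}2,\qquad r_0=2+\tfrac2m=\tfrac{2(n+3)}{n+1},\qquad I_0=[2,4],\qquad I_1=[\tfrac32,5].$$
Given $\lambda\ge1$ and $0<\tau\le1$, we set $a=\lambda^{-n}$ and $M=\tau a^2\lambda^{n-2}$. Then
$$\tau^{1/\tilde q'}a^{1/\tilde r'}=M^{1/2}a^\sigma\lambda^\delta\tau^{-\gamma}.\tag{1.5}$$

## 2. The counterexample

We prove Theorem 2(i). By acceptability, $r\ge2$. Let $c>0$ be a small constant, $H$ a large integer and $\lambda=H^2$.

For $0\le\theta\le c/\lambda$, write $\lambda^2\theta=Hk+b$ with $k\in\mathbb Z$ and $0\le b<H$. Then $0\le k\le cH$. Define
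$$g(\theta)=\frac{2Hk+b}\lambda,\qquad A=\Big\{(\theta,y):0\le\theta\le\frac c\lambda,\ |y-g(\theta)e_1|\le\frac c\lambda\Big\}.$$
We have $|g|\le2c$ and $|A|\approx\lambda^{-n-1}$. For $0\le j<N\le\lambda$, let $s_j=j/\lambda$ and $F_j(s,y)=1_A(s-s_j,y)$.

Let $t\in[2,3]$ and $x=2\lambda(t-s_j)\varrho\omega$, where $0<\varrho\le1$ and $\omega\in S^{n-1}$. For $(\theta,y)\in A$, Taylor expansion gives
$$\begin{aligned}\frac{|x-y|^2}{4(t-s_j-\theta)}-\frac{|x|^2}{4(t-s_j)}&=\lambda^2\theta\varrho^2-\lambda g(\theta)\varrho\omega_1+O(c)\\&=Hk(\varrho-\omega_1)^2-kH\omega_1^2+b\varrho(\varrho-\omega_1)+O(c).\end{aligned}\tag{2.1}$$
The set
$$\Omega=\{\omega\in S^{n-1}:\tfrac12\le\omega_1\le\tfrac34,\ \operatorname{dist}(H\omega_1^2,2\pi\mathbb Z)\le1/H\}$$
has measure $\approx1/H$. Let $Z_j(t)$ consist of the points $x$ as above with $\omega\in\Omega$ and $|\varrho-\omega_1|\le c/H$. For these points, (2.1) is $O(c)$ modulo $2\pi$. Hence
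$$|\mathcal DF_j(t,x)|\gtrsim\lambda^{-n-1}\ \text{ on }Z_j(t),\qquad|Z_j(t)|\approx\lambda^{n-1}.$$
Every point of $Z(t)=\bigcup_jZ_j(t)$ has direction $\omega\in\Omega$ and modulus $2\lambda t\omega_1+O(N+H)$. Thus $|Z(t)|\lesssim\lambda^{n-1}(1+N/H)$.

Put $\tau=N/\lambda$ and $F=\sum_j\pm F_j$, with independent random signs. The Khintchine–Kahane inequality gives
$$\mathbb E\|\mathcal DF(t)\|_{L^2(Z(t))}\gtrsim(N\lambda^{-n-3})^{1/2}=M^{1/2}.$$
Integrate over $t\in[2,3]$ and apply Hölder's inequality. For some choice of signs,
$$\|\mathcal DF\|_{L^qL^r}\gtrsim M^{1/2}\big(\lambda^{n-1}(1+N/H)\big)^{-\sigma}.$$
Since $\|F\|_{L^{\tilde q'}L^{\tilde r'}}\lesssim\tau^{1/\tilde q'}a^{1/\tilde r'}$, (1.1) and (1.5) imply
$$\Big(\frac\lambda{1+N/H}\Big)^\sigma\lesssim\lambda^\delta\Big(\frac\lambda N\Big)^\gamma .$$
The choices $N=\lambda$, $N=H$ and $N=1$ give (1.4). ∎

## 3. The smoothed density

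Fix $\phi\in C_c^\infty((-1,1)^n)$ with $\sum_{k\in\mathbb Z^n}\phi(\cdot-k)=1$. Let $w(x)=\langle x\rangle^{-10n}$, so that $w*w\approx w$. For $f\in L^2$, put $\hat f_k=\phi(\cdot-k)\hat f$, $u=e^{it\Delta}f$ and $u_k=e^{it\Delta}f_k$. For $Q\subset\mathbb R^n$ define
$$u_Q=\sum_{k\in Q}u_k,\qquad M_Q=\sum_{k\in Q}\|f_k\|_2^2,\qquad\rho_Q(t,x)=\sum_{k\in Q}(|f_k|^2*w)(x-2tk).$$
Write $\rho=\rho_{\mathbb R^n}$. Let $\nu_f$ be the measure that gives the line $X(t)=y+2tk$ the weight $|f_k(y)|^2dy$. Then
$$\rho(t,x)=\int w(x-X(t))\,d\nu_f(X).$$
For each measurable set $\mathcal X$ of lines, $f\mapsto\nu_f(\mathcal X)^{1/2}$ is a seminorm bounded by $C\|f\|_2$.

**Lemma 3.** *For all $t$ we have $|u_k|^2\lesssim\langle t\rangle^C\rho_{\{k\}}$. For $|t|\le5$,*
$$|u_Q(t)|^2*w\lesssim\rho_Q(t),\qquad\rho(t)\lesssim|u(t)|^2*w .$$

*Proof.* On frequencies in $k+[-1,1]^n$, the operator $e^{it\Delta}$ is convolution with a kernel that is $O(\langle t\rangle^Cw(x-2tk))$. Cauchy–Schwarz gives the first claim. Applied to $e^{-it\Delta}$, it also gives
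$$|f_k(y)|^2\lesssim(|u_k(t)|^2*w)(y+2tk),\qquad|t|\le5.\tag{3.1}$$
Take $\varphi\ne0$ with $\hat\varphi\in C_c^\infty$. By Plancherel, $|u_Q|^2*|\varphi|^2\lesssim\sum_{k\in Q}|u_k|^2*|\varphi|^2$. Since $w*|\varphi|^2\approx w$, the second claim follows.

Finally, $u_k(t,x)=\int u(t,x-y)\check\phi(y)e^{ik\cdot y}dy$. Bessel's inequality on cubes of side $2\pi$ gives $\sum_k|u_k(t)|^2\lesssim|u(t)|^2*w$. With (3.1), this proves the last claim. ∎

## 4. The density controls the wave

**Proposition 4.** *Suppose that $\|f\|_2\le1$ and $\int_{I_1}\int\rho^2\le E$. Then, for $0<\varepsilon<\frac1{n+3}$,*
$$\|u\|_{L^{r_0}(I_0\times\mathbb R^n)}\lesssim_\varepsilon E^{\frac1{n+3}-\varepsilon}.$$

We use the decoupling theorem of Bourgain and Demeter [2] in the following form. For $\xi\in\mathbb R^d$ let
$$\Theta(\xi,R)=\{(\omega,\zeta)\in\mathbb R^{1+d}:|\zeta-\xi|\le C_0/R,\ |\omega+|\zeta|^2|\le C_0/R^2\}.$$
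Let $p=2(d+2)/d$. Suppose the points $\xi\in B(0,C_0)$ are $1/R$-separated and $G_\xi$ has Fourier support in $\Theta(\xi,R)$. Then
$$\Big\|\sum G_\xi\Big\|_p^2\lesssim_{\varepsilon,C_0}R^\varepsilon\sum\|G_\xi\|_p^2.\tag{4.1}$$

For a symmetric convex body $U\subset\mathbb R^{1+d}$ with norm $\|\cdot\|_U$, and for $N\ge d+2$, set $\eta_U^N(z)=|U|^{-1}(1+\|z\|_U)^{-N}$. We have
$$\eta^N_U(z-z')\le(1+\|z'\|_U)^N\eta_U^N(z).\tag{4.2}$$
Hence $\kappa*\eta_U^N\lesssim\eta_U^N$ whenever $\kappa\ge0$ and $\int(1+\|z\|_U)^N\kappa\lesssim1$. In particular,
$$\eta_{U'}^{N+d+2}*\eta_U^N\lesssim\eta_U^N\quad\text{if }U'\subset CU.\tag{4.3}$$
We write $T(\xi,K)=\{(t,x):|t|\le K^{-2},\ |x-2t\xi|\le K^{-1}\}$.

### 4.1. Weighted decoupling

The next lemma is a form of the weighted estimate that Carbery, Iliopoulou and Wang [3] derived from refined decoupling [7]. We prove it directly from (4.1).

**Lemma 5.** *Let $d=n-1$. Consider a family of points $\xi\in B(0,C_0)\subset\mathbb R^d$, with at most $C_0$ of them in any ball of radius $1/R$. Let $g_\xi$ be bounded functions with Fourier support in $\Theta(\xi,R)$. Then, for all $V\ge0$,*
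$$\int\Big|\sum g_\xi\Big|^2V^{1/m}\lesssim_{\varepsilon,N,C_0}R^\varepsilon\sum\int|g_\xi|^2\big(V*\eta^N_{T(\xi,1/R)}\big)^{1/m}.$$

*Proof.* Note that $2/p+1/m=1$. Fix a large integer $J$. After changing $R$ by a factor of at most $2^J$, we may assume $R=\Lambda^J$ with $\Lambda\in\mathbb N$.

For a grid cube $\theta$ of side $\Lambda^{-j}$, $0\le j\le J$, with centre $c_\theta$, let $g_\theta=\sum_{\xi\in\theta}g_\xi$. Fix $\varphi\neq0$ with $\hat\varphi\in C_c^\infty(\mathbb R^{1+d})$. Let $\varphi_\theta$ be its linear rescaling from $T(0,1)$ to $\Lambda^2T(c_\theta,\Lambda^{-j})$, normalized in $L^p$.

Rescale $\theta$ parabolically to the unit cube. Then (4.1), at scale $\Lambda$, applies to the functions $g_{\theta'}\varphi_\theta(z-\cdot)$, where $\theta'$ runs over the children of $\theta$. This gives the pointwise bound
$$(|g_\theta|^p*|\varphi_\theta|^p)^{2/p}\lesssim\Lambda^\varepsilon\sum_{\theta'}(|g_{\theta'}|^p*|\varphi_\theta|^p)^{2/p}.\tag{4.4}$$
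Let $\kappa_\theta$ be the unit mass at $0$ when $j=0$, and set $\kappa_{\theta'}=\kappa_\theta*|\varphi_\theta|^p$. Define
$$\mathcal I_\theta=\int(|g_\theta|^p*\kappa_\theta)^{2/p}(V*\kappa_\theta)^{1/m}.$$
By Hölder's inequality, this integral can only increase when both functions in parentheses are convolved with the probability density $|\varphi_\theta|^p$. Then (4.4) and Minkowski's inequality in $L^{p/2}(\kappa_\theta)$ give $\mathcal I_\theta\lesssim\Lambda^\varepsilon\sum_{\theta'}\mathcal I_{\theta'}$.

After $J$ steps each cube contains $O(1)$ points. So the left side of the lemma is at most a constant times
$$R^\varepsilon\sum_\xi\int(|g_\xi|^p*\kappa_\xi)^{2/p}(V*\kappa_\xi)^{1/m},$$
where $\kappa_\xi$ is the kernel of the last cube containing $\xi$.

Put $T=T(\xi,1/R)$ and $U=\Lambda^2T$. Each of the $J$ factors of $\kappa_\xi$ is scaled to a body contained in $CU$. Hence all moments of $\kappa_\xi$ with respect to $\|\cdot\|_U$ are $O(1)$. The Fourier support of $g_\xi$ gives $|g_\xi|^2\lesssim|g_\xi|^2*\eta_T^N$, so by (4.2),
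$$(|g_\xi|^p*\kappa_\xi)^{2/p}\lesssim\Lambda^C|g_\xi|^2*\eta_U^N.$$
Move this convolution to the other factor. By Jensen's inequality and (4.2),
$$\eta_U^N*(V*\kappa_\xi)^{1/m}\lesssim(V*\eta_U^N)^{1/m}\lesssim\Lambda^C(V*\eta_T^N)^{1/m}.$$
The exponent $C$ depends only on $n$ and $N$. The total loss is $R^{\varepsilon+2C/J}$, which suffices. ∎

The same exponent works in one more dimension when the weight varies slowly in one spatial direction.

**Lemma 6.** *Let the points $\xi\in B(0,C_0)\subset\mathbb R^n$ be $1/R$-separated. Let $v_\xi$ be free Schrödinger waves with $L^2$ data and frequencies in $B(\xi,C_0/R)$. Suppose that $V\ge0$ and that, for some unit vector $e$,*
$$V(t,x+he)\le(1+|h|/R^2)^NV(t,x)\quad\text{for all }t,x,h.$$
*Then*
$$\int\Big|\sum v_\xi\Big|^2V^{1/m}\lesssim_{\varepsilon,N,C_0}R^\varepsilon\sum\int|v_\xi|^2\big(V*\eta^N_{T(\xi,1/R)}\big)^{1/m}.$$

*Proof.* Rotate so that $e=e_1$, and write $x=(x_1,x')$. Take $\varphi$ with $\hat\varphi\in C_c^\infty(\mathbb R)$ and $|\varphi|\ge1$ on $[-1,1]$. Put $\varphi_c(x_1)=R^{-1}\varphi((x_1-c)/R^2)$ and $V_c(t,x')=V(t,c,x')$. Then
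$$V(t,x)^{1/m}\lesssim\int|\varphi_c(x_1)|^2V_c(t,x')^{1/m}\,dc.$$

Fix $c$ and take the Fourier transform of $\varphi_cv_\xi$ in $x_1$, at frequency $\zeta_1$. It vanishes unless $|\xi_1-\zeta_1|\lesssim1/R$. Among the remaining $\xi$, any ball of radius $1/R$ contains $O(1)$ projections $\xi'$. After multiplication by $e^{it\zeta_1^2}$, this function of $(t,x')$ has Fourier support in $\Theta(\xi',R)$, with a larger $C_0$. Lemma 5 and Plancherel in $x_1$ therefore give
$$\int\Big|\varphi_c\sum v_\xi\Big|^2V_c^{1/m}\lesssim R^\varepsilon\sum\int|\varphi_cv_\xi|^2\big(V_c*\eta^{2N}_{T(\xi',1/R)}\big)^{1/m}.$$
If $|y_1-2s\xi_1|\le R$, the hypothesis on $V$ gives
$$V_c(t-s,x'-y')\lesssim\Big(1+\frac{|x_1-c|}{R^2}\Big)^N\Big(1+\frac{|s|}{R^2}\Big)^NV(t-s,x-y).$$
Averaging over these $y_1$, we obtain
$$V_c*\eta^{2N}_{T(\xi',1/R)}(t,x')\lesssim\Big(1+\frac{|x_1-c|}{R^2}\Big)^NV*\eta^N_{T(\xi,1/R)}(t,x).$$
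Insert this and integrate in $c$. ∎

### 4.2. A bilinear estimate

The intensity of a transverse wave, once averaged, varies slowly in the direction of the relative velocity. This leads to the following estimate, at the exponent of Tao's bilinear restriction theorem [11]. As in Guth's proof of multilinear Kakeya [6], we first narrow the directions and then iterate over many short ranges of scales.

**Lemma 7.** *Let $Q_1,Q_2$ be half-open dyadic cubes of side $L\ge1$. If $L>1$, assume that their distance is $\approx L$. Then*
$$\int_{I_0}\!\int|u_{Q_1}|^2|u_{Q_2}|^{2/m}\lesssim_\varepsilon L^\varepsilon M_{Q_1}^{1-1/m}\Big(\int_{I_1}\!\int\rho_{Q_1}\rho_{Q_2}\Big)^{1/m}.$$

*Proof.* For bounded $L$, use $|u_{Q_i}|^2\lesssim L^n\rho_{Q_i}$ and Hölder's inequality.

Now fix a large integer $J$ and let $L$ be large in terms of $J$. Let $R$ be the largest power of $2$ with $R^{J+2}\le L$, and put $K_j=R^{J-j}$ for $0\le j\le J$. Implicit constants may depend on $J$, but the exponent in a factor $R^C$ will not.

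At a cost of $R^C$, we may replace $Q_1,Q_2$ by dyadic subcubes $P_1,P_2$ of side $K_0$. Let $\xi_Q$ denote the lower corner of a cube $Q$, and put
$$v=u_{P_2},\qquad\xi_i=\xi_{P_i},\qquad e=\frac{\xi_2-\xi_1}{|\xi_2-\xi_1|}.$$
Then $|\xi_2-\xi_1|\approx R^2K_0$. For a dyadic cube $Q\subset P_1$ of side $K=K_j$, set
$$T_Q=T(\xi_Q,K),\qquad U_Q=T_Q+\{(0,he):|h|\le R^2/K\}.$$
Thus $|U_Q|\approx R^2|T_Q|$. Let $W_i$ be $|v|^2$ restricted to the times within $i/K_0$ of $I_0$. For $i\le J+1$, these times lie in $I_1$.

*Step 1: transport.* For $1\le K\le K_0$, $|h|\le1/(KK_0)$ and any $N$,
$$\int|v(t,y)|^2\langle K(y-x)\rangle^{-N}dy\lesssim\int|v(t+h,y)|^2\langle K(y-x-2h\xi_2)\rangle^{-N}dy.\tag{4.5}$$
To prove this, use a Galilean transformation to reduce to $\xi_2=0$. Let $\psi=\langle K(\cdot-x)\rangle^{-N}$, so $|\nabla\psi|\lesssim K\psi$. The frequency support gives $\int|\nabla v|^2\psi\lesssim K_0^2\int|v|^2\psi$. The local conservation of mass now yields $|\frac d{dt}\int|v|^2\psi|\lesssim KK_0\int|v|^2\psi$, and Gronwall's inequality proves (4.5).

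We claim that
$$W_i*\eta_{T_Q}^{N+n+2}\lesssim W_{i+1}*\eta^N_{U_Q}.\tag{4.6}$$
Let $\chi=|T_Q|^{-1}1_{T_Q}$. By (4.5), for each $|h|\le1/(KK_0)$,
$$W_i*\chi(t,x)\lesssim W_{i+1}*\eta_{T_Q}^{N+2}(t+h,x+2h\xi_2).$$
The vector $(h,2h\xi_1)$ lies in $CT_Q$, so by (4.2) it may be dropped from the translation. The remaining translation $(0,2h(\xi_2-\xi_1))$ runs over a segment of length $\approx R^2/K$ in direction $e$.

Average over $h$. On this segment, $N$ powers of the weight are $\lesssim(1+\|z\|_{U_Q})^{-N}$, and the other two powers have average $O(R^{-2})$. Hence $W_i*\chi\lesssim W_{i+1}*\eta_{U_Q}^N$. Since $\eta_{T_Q}^{N+n+2}\lesssim\eta_{T_Q}^{N+n+2}*\chi$, (4.3) gives (4.6).

*Step 2: iteration.* Let $N_*$ be large, depending only on $n$. Put $N_j=N_*+(J-j)(n+2)$ and
$$\mathcal J_j=\sum_{Q\subset P_1\text{ of side }K_j}\ \int_{\mathbb R^{1+n}}|u_Q|^2\big(W_{j+1}*\eta_{U_Q}^{N_j}\big)^{1/m}.$$
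The frequency support of $v$ gives
$$|v(t,x)|^2\lesssim K_0^n\int|v(t,y)|^2\langle K_0(y-x)\rangle^{-N_0}dy.$$
Apply (4.5) and average over $|h|\le K_0^{-2}$. Since $(h,2h\xi_2)\in CU_{P_1}$, we get $W_0\lesssim R^2W_1*\eta_{U_{P_1}}^{N_0}$. So the integral we must estimate is $\lesssim R^C\mathcal J_0$.

Let $Q$ have side $K_j$ with $j<J$, and put $V=W_{j+1}*\eta_{U_Q}^{N_j}$. By (4.2),
$$V(t,x+he)\le(1+K_j|h|/R^2)^{N_j}V(t,x).$$
After a Galilean transformation and parabolic rescaling, Lemma 6 gives
$$\int|u_Q|^2V^{1/m}\lesssim R^\varepsilon\sum_{Q'\subset Q\text{ of side }K_{j+1}}\int|u_{Q'}|^2\big(V*\eta^{N_j}_{T_{Q'}}\big)^{1/m}.$$
By (4.6), (4.3) and the inclusion $U_Q\subset CU_{Q'}$, we have $V*\eta_{T_{Q'}}^{N_j}\lesssim W_{j+2}*\eta_{U_{Q'}}^{N_{j+1}}$. Therefore $\mathcal J_j\lesssim R^\varepsilon\mathcal J_{j+1}$.

*Step 3: the unit scale.* A unit cube $Q$ contains one lattice point $k=\xi_Q$. Since $W_{J+1}$ vanishes for $|t|>5$,
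$$W_{J+1}*\eta_{U_Q}^{N_*}\lesssim R^C\langle t\rangle^{-2m}\,W_{J+1}*\eta_{T(k,1)}^{N_*-2m}.$$
Apply Hölder's inequality in $(k,t,x)$ for the measure $\langle t\rangle^{-2}|u_k|^2\,dt\,dx$, whose total mass is $\lesssim M_{P_1}$. This gives
$$\mathcal J_J\lesssim R^CM_{P_1}^{1-1/m}\Big(\int_{I_1}\!\int|v|^2\sum_{k\in P_1}|u_k|^2*\eta_{T(k,1)}^{N_*-2m}\Big)^{1/m}.$$
If $N_*$ is large enough, Lemma 3 bounds the sum over $k$ by $C\rho_{P_1}$. Since $\rho_{P_1}\approx\rho_{P_1}*w$, the same lemma gives $\int|v|^2\rho_{P_1}\,dx\lesssim\int\rho_{P_2}\rho_{P_1}\,dx$. The total loss is $R^{J\varepsilon+C}\le L^{\varepsilon+C/J}$, which suffices. ∎

### 4.3. Proof of Proposition 4

We use the Whitney decomposition of Tao, Vargas and Vega [12]. By Fatou's lemma it is enough to treat finite partial sums of $\sum u_k$.

For dyadic cubes of side $L\ge1$, write $Q\sim Q'$ if they are not adjacent but their parents are. When $L=1$, also include adjacent and equal cubes. Then $u^2=\sum_LG_L$, where $G_L=\sum_{Q\sim Q'}u_Qu_{Q'}$ is the sum over cubes of side $L$.

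For fixed $L$, the spatial Fourier supports of these products lie in cubes whose doubles have bounded overlap. Interpolation between $L^1$ and $L^2$ gives
$$\|G_L\|_{r_0/2}^{r_0/2}\lesssim\sum_{Q\sim Q'}\|u_Qu_{Q'}\|_{r_0/2}^{r_0/2},$$
with all norms taken on $I_0\times\mathbb R^n$. Also
$$|u_Qu_{Q'}|^{r_0/2}\le|u_Q|^2|u_{Q'}|^{2/m}+|u_{Q'}|^2|u_Q|^{2/m}.$$
By Lemma 7 and Hölder's inequality,
$$\|G_L\|_{r_0/2}^{r_0/2}\lesssim L^\varepsilon\Big(\sum_{Q\sim Q'}\int_{I_1}\!\int\rho_Q\rho_{Q'}\Big)^{1/m}.$$
The last sum is at most $E$. It is also $O(1/L)$, because $\int_{I_1}\int w(x-X(t))w(x-X'(t))\,dx\,dt\lesssim1/L$ for each pair of lines involved. Since $mr_0=n+3$,
$$\|u\|_{r_0}^2\lesssim\sum_LL^\varepsilon\min(E,1/L)^{\frac2{n+3}}\lesssim E^{\frac2{n+3}-2\varepsilon}.\qquad∎$$

## 5. The density generated by a thin source

Call $F$ a *source of type $(\tau,a)$* if:

- $|F|\le1$;
- $F(s,\cdot)=0$ for $s$ outside a set $S\subset[0,1]$ with $|S|\le\tau$;
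- each $F(s,\cdot)$ vanishes outside a set of measure at most $a$.

In this section $a=\lambda^{-n}\le1$, $f=\int e^{-is\Delta}F(s)\,ds$ and $\nu=\nu_f$. With $z=(s,y)$,
$$u(t,x)=\int G_z(t,x)F(z)\,dz,\qquad G_z(t,x)=(4\pi i(t-s))^{-n/2}e^{i|x-y|^2/4(t-s)}.$$
For $S'\subset S$, let $f_{S'}$, $u_{S'}$ and $\nu_{S'}$ be the corresponding objects for $1_{S'}(s)F$.

**Lemma 8.** *We have $\|f_{S'}\|_2^2\lesssim|S'|a^2\lambda^{n-2}$. In particular, $\|f\|_2^2\lesssim M$. If $|t|\le5$ and $h/10\le|t-s|\le h$ for all $s\in S'$, then for $R\ge1$ and $x_0\in\mathbb R^n$,*
$$\nu_{S'}\{|X(t)-x_0|\le R\}\lesssim|S'|a^2\min(\lambda,R/h)^{n-2}.\tag{5.1}$$

*Proof.* Since $n\ge3$,
$$\int_{\mathbb R}\min(\mu^n,|s|^{-n/2})\,ds\approx\mu^{n-2}\qquad(\mu>0).\tag{5.2}$$
Unitarity and the dispersive estimate give
$$|\langle e^{-is\Delta}F(s),e^{-is'\Delta}F(s')\rangle|\lesssim a^2\min(\lambda^n,|s-s'|^{-n/2}).$$
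This proves the first claim, and hence (5.1) with $\lambda$ in place of the minimum.

By Lemma 3, the left side of (5.1) is also $\lesssim\int|u_{S'}(t,x)|^2w((x-x_0)/R)\,dx$. The product $G_z\overline{G_{z'}}$ has modulus $\approx h^{-n}$. Its phase is $\alpha|x|^2$ plus an affine function of $x$, where $|\alpha|\approx|s-s'|/h^2$. Since $w$ and $\hat w$ are integrable,
$$\Big|\int G_z\overline{G_{z'}}\,w\Big(\frac{x-x_0}R\Big)dx\Big|\lesssim h^{-n}\min(R^n,|\alpha|^{-n/2})\approx\min\big((R/h)^n,|s-s'|^{-n/2}\big).$$
Integrate against $|F(z)F(z')|$ and use (5.2). ∎

**Proposition 9.** *We have*
$$\int_{I_1}\!\int\rho^2\lesssim\log(2\lambda)\,M^2a\lambda\qquad(n\ge3),\tag{5.3}$$
$$\int_{I_1}\!\int\rho^2\lesssim\log(2\lambda)\,M^2a\lambda^{1/2}\tau^{-1}\qquad(n\ge4).\tag{5.4}$$

*Proof.* By Lemma 3 and $\rho*w\approx\rho$,
$$\int_{I_1}\!\int\rho^2\lesssim\int_{I_1}\!\int\rho|u|^2\le\iint|F(z)F(z')||\Phi(z,z')|\,dz\,dz',\tag{5.5}$$
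where $\Phi(z,z')=\int_{I_1}\int\rho\,G_z\overline{G_{z'}}$. Fix $z=(s,y)$ and $z'=(s',y')$ with $\ell=|s-s'|>0$.

Let $\Gamma$ be the affine path with $\Gamma(s)=y$ and $\Gamma(s')=y'$. Expanding the squares gives
$$G_z\overline{G_{z'}}=c(t)e^{i\alpha(t)|x-\Gamma(t)|^2},\qquad\alpha(t)=\frac{s-s'}{4(t-s)(t-s')}.$$
On $I_1$ we have $|c|+|c'|\lesssim1$, $|\alpha|\approx\ell$ and $|\alpha'|\lesssim\ell$. For a line $X$, put $Y=X-\Gamma$. Then
$$\Phi=\int\!\!\int_{I_1}c(t)\,e^{i\alpha(t)|Y(t)|^2}\,\Psi\big(\alpha(t),2\alpha(t)Y(t)\big)\,dt\,d\nu(X),\tag{5.6}$$
where $\Psi(\alpha,\beta)=\int w(x)e^{i\alpha|x|^2+i\beta\cdot x}dx$. Integration by parts gives $|\Psi|+|\nabla\Psi|\lesssim\langle\beta\rangle^{-2n-1}$ for $|\alpha|\le1$.

*Proof of (5.3).* Take absolute values in (5.6) and apply (5.1) with $h=5$ and $R=2^i/\ell$, $i\ge0$. This gives
$$|\Phi|\lesssim\tau a^2\min(\lambda,1/\ell)^{n-2}.$$
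Thus (5.5) is $\lesssim\tau^2a^4\lambda^{n-3}\log(2\lambda)$, which is (5.3).

*Proof of (5.4).* We now use the oscillation along each line. Since $Y$ is affine,
$$\alpha(t)|Y(t)|^2=\text{const}+\frac14\Big(\frac{|Y(s)|^2}{t-s}-\frac{|Y(s')|^2}{t-s'}\Big).$$
In the variable $b=1/(t-s')$, the last fraction is linear and $1/(t-s)=b/(1-(s-s')b)$. So the second derivative of the phase in $b$ has size $\approx\ell|Y(s)|^2$.

Let $D=\min_{I_1}|Y|=|Y(t_0)|$. On $I_1$ we have $|Y(t)|\ge\frac13(D+|Y'||t-t_0|)$. The derivative of the amplitude in (5.6) is
$$O\big(\langle\ell Y(t)\rangle^{-2n-1}(1+\ell|Y(t)|+\ell|Y'|)\big).$$
Hence the supremum and the total variation of the amplitude are $\lesssim\langle\ell D\rangle^{-2n}$. Use van der Corput's lemma when $|Y(s)|>1$, and the trivial bound otherwise. We get
$$|\Phi|\lesssim\ell^{-1/2}\int\langle\ell D\rangle^{-2n}\langle Y(s)\rangle^{-1}d\nu.\tag{5.7}$$

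We claim that for $R\ge1$ and $\mu=\min(R,\lambda)$,
$$\int_{D\le R}\langle Y(s)\rangle^{-1}d\nu\lesssim a^2\mu^{n-3}\log(2\lambda).\tag{5.8}$$

First consider the lines with $|Y(s)|>\mu$. If $\mu=\lambda$, the bound on the total mass suffices. If $\mu=R$, these lines have $|Y'|\lesssim|Y(s)|$. They therefore satisfy $|Y(t)|\le2R$ on a subset of $I_1$ of length $\gtrsim R/|Y(s)|$. By (5.1), their contribution is
$$\lesssim R^{-1}\int_{I_1}\nu\{|Y(t)|\le2R\}\,dt\lesssim a^2R^{n-3}.$$

Next, for dyadic $1\le L\le2\mu$, let $\mathcal X_L=\{D\le R,\ |Y(s)|\le L\}$. These lines satisfy $|Y(3)|\lesssim R$. For dyadic $h\le1$, put $S_h=\{s''\in S:h/2<|s''-s|\le h\}$. Applying (5.1) once at time $3$ and once at time $s$ gives
$$\nu_{S_h}(\mathcal X_L)\lesssim ha^2\min(\mu,L/h)^{n-2}.$$
Since $n\ge4$, the right side decays geometrically on both sides of $h=L/\mu$. By the seminorm property,
$$\nu(\mathcal X_L)\le\Big(\sum_h\nu_{S_h}(\mathcal X_L)^{1/2}\Big)^2\lesssim a^2L\mu^{n-3}.$$
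Dividing by $L$ and summing over $L$ proves (5.8).

Apply (5.8) in (5.7) with $R=2^i/\ell$, $i\ge0$. This gives
$$|\Phi|\lesssim a^2\ell^{-1/2}\min(\lambda,1/\ell)^{n-3}\log(2\lambda).$$
For $n\ge4$ we have $\int_0^1\ell^{-1/2}\min(\lambda,1/\ell)^{n-3}d\ell\lesssim\lambda^{n-7/2}$. Thus (5.5) is $\lesssim\tau a^4\lambda^{n-7/2}\log(2\lambda)$, which is (5.4). ∎

## 6. Proofs of the theorems

### 6.1. A local estimate with the iterated weak norm

**Proposition 10.** *Let $2<r<\tilde r<\infty$ and $1<q,\tilde q<\infty$. Suppose that $\sigma=\sigma_1+\sigma_2+\sigma_3$ with $\sigma_i\ge0$, and with $\sigma_1=0$ if $n=3$. Assume*
$$\begin{gathered}(n+3)(\sigma_1+\sigma_2)+2\sigma_3\le1,\qquad\tfrac1q>m(\sigma_1+\sigma_2),\\ \delta>\tfrac12\sigma_1+\sigma_2+2\sigma_3,\qquad\gamma>\sigma_1-\sigma_3.\end{gathered}\tag{6.1}$$
*Then, for $F$ supported in $[0,1]\times\mathbb R^n$,*
$$\|\mathcal DF\|_{L^q(I_0;L^r)}\lesssim\Big\|\,\|F(s,\cdot)\|_{L^{\tilde r',\infty}_y}\Big\|_{L^{\tilde q',\infty}_s}.\tag{6.2}$$

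*Proof.* First let $F$ have type $(\tau,a)$ with $a\le1$. On $I_0$ we have $\mathcal DF=u$. Lemma 8 and the dispersive estimate give
$$\|u\|_{L^\infty L^2}\lesssim M^{1/2},\qquad\|u\|_{L^\infty L^\infty}\lesssim\tau a=M^{1/2}(a\lambda^2\tau)^{1/2}.$$
Propositions 4 and 9 give
$$\|u\|_{L^{r_0}L^{r_0}}\lesssim\lambda^\varepsilon M^{1/2}(a\lambda^{1/2}\tau^{-1})^{\frac1{n+3}}\qquad(n\ge4),$$
$$\|u\|_{L^{r_0}L^{r_0}}\lesssim\lambda^\varepsilon M^{1/2}(a\lambda)^{\frac1{n+3}}\qquad(n\ge3).$$
Here the loss in Proposition 4 is a small power of $\lambda$, because both values of $E$ are at least $\lambda^{-n}$.

Combine these bounds by Hölder's inequality. Give the two $L^{r_0}$ bounds the weights $(n+3)\sigma_1$ and $(n+3)\sigma_2$, the $L^\infty$ bound the weight $2\sigma_3$, and the $L^2$ bound the remaining weight. The resulting spatial exponent is $r$. The reciprocal time exponent is $m(\sigma_1+\sigma_2)<1/q$. Therefore
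$$\|u\|_{L^q(I_0;L^r)}\lesssim M^{1/2}a^\sigma\lambda^{\sigma_1/2+\sigma_2+2\sigma_3+\varepsilon}\,\tau^{\sigma_3-\sigma_1}.$$
By (1.5) and (6.1), there is $\varepsilon_0>0$ such that
$$\|\mathcal DF\|_{L^q(I_0;L^r)}\lesssim\tau^{1/\tilde q'}a^{1/\tilde r'}\big(\tau\min(a,1/a)\big)^{\varepsilon_0}.\tag{6.3}$$
For $a>1$, the $L^{r'}\to L^r$ dispersive estimate bounds the left side by $C\tau a^{1/r'}$. Since $r<\tilde r$ and $\tilde q<\infty$, (6.3) holds in this case too, for small $\varepsilon_0$.

Now let the right side of (6.2) equal $1$, and put $g(s)=\|F(s)\|_{L^{\tilde r',\infty}}$. Split $[0,1]$ into level sets $S_j$, $j\le0$, with $|S_j|\le2^j$ and $g\lesssim2^{-j/\tilde q'}$ on $S_j$. Split each slice into the sets
$$\{y:2^{-i/\tilde r'}g(s)<|F(s,y)|\le2^{(1-i)/\tilde r'}g(s)\},\qquad i\in\mathbb Z,$$
which have measure at most $2^i$. This writes $F=C\sum_{i,j}2^{-j/\tilde q'-i/\tilde r'}F_{ij}$, with $F_{ij}$ of type $(2^j,2^i)$. Summing (6.3) proves (6.2). ∎

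### 6.2. From local to global

Assume the hypotheses of Proposition 10, together with (1.2) and $\beta:=1/q+1/\tilde q<1$. We show that (1.1) follows.

As in [5], tile $\{s<t\}$ by squares $J\times I$, where $I$ and $J$ are dyadic intervals of equal length $h$ and $I=J+2h$ or $I=J+3h$. Since the inequalities involving $q$ and $\gamma$ in (6.1) are strict, (6.2) holds with slightly larger time exponents $q_1>q$ and $\tilde q_1>\tilde q$.

Let $\mathcal M$ be the Hardy–Littlewood maximal operator in time. For a test function $G$, set
$$A=\big(\mathcal M\|F(\cdot)\|_{\tilde r'}^{\tilde q_1'}\big)^{1/\tilde q_1'},\qquad B=\big(\mathcal M\|G(\cdot)\|_{r'}^{q_1'}\big)^{1/q_1'}.$$
Rescaling (6.2) gives
$$\Big|\int_I\!\int_J\langle e^{i(t-s)\Delta}F(s),G(t)\rangle\,ds\,dt\Big|\lesssim h^{2-\beta}\inf_JA\,\inf_IB\lesssim\int_I\!\int_J\frac{A(s)B(t)}{|t-s|^\beta}\,ds\,dt.$$
Sum over the squares. The Hardy–Littlewood–Sobolev inequality and the maximal theorem give
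$$|\langle\mathcal DF,G\rangle|\lesssim\|A\|_{\tilde q'}\|B\|_{q'}\lesssim\|F\|_{L^{\tilde q'}L^{\tilde r'}}\|G\|_{L^{q'}L^{r'}}.$$
This proves (1.1).

### 6.3. Proof of Theorem 2(ii) and (iii)

If $\delta>2\sigma$, then (1.3) holds and the Foschi–Vilela theorem applies. Otherwise take $\delta'$ slightly smaller than $\delta$ and set
$$(\sigma_1,\sigma_2,\sigma_3)=\begin{cases}(2\sigma-2\delta',\ 2\delta'-\sigma,\ 0),&\sigma/2<\delta\le\sigma,\\(0,\ 2\sigma-\delta',\ \delta'-\sigma),&\sigma<\delta\le2\sigma.\end{cases}$$
Then $\sigma_1/2+\sigma_2+2\sigma_3=\delta'<\delta$. The strict form of (1.4) gives $\gamma>\sigma_1-\sigma_3$, and by hypothesis $1/q>m\sigma$.

It remains to check the first condition in (6.1). By (1.2),
$$\frac1q+\gamma=n\sigma-\frac\delta2.\tag{6.4}$$
So $1/q+1/\tilde q<1$ means $2n\sigma-\delta<1$. For $\delta'$ close to $\delta$, this gives
$$(2n-\tfrac12)\sigma_1+(2n-1)\sigma_2+(2n-2)\sigma_3<1.$$
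When $n\ge4$, this implies the required condition. In case (iii) we have $\sigma_1=0$, and the condition follows from $6\sigma<1$. Section 6.2 now gives (1.1). ∎

### 6.4. Proof of Theorem 1

The inequality $\delta\ge\sigma/2$ is the first inequality defining $\mathcal P_n$. Theorem 2(i) and symmetry therefore give $\mathcal R_n\subset\mathcal P_n$.

Let $n\ge4$ and take an interior point of $\mathcal P_n$ with $r\le\tilde r$. If $r=\tilde r$ or $\delta>2\sigma$, apply the Foschi–Vilela theorem with $\frac1q=\frac n2(\frac12-\frac1r)$ and $\frac1{\tilde q}=\frac n2(\frac12-\frac1{\tilde r})$.

Otherwise $\sigma/2<\delta\le2\sigma$. Choose $1/q=(m+\frac14)\sigma$ and define $\tilde q$ by (1.2). By (6.4) and $n\ge4$,
$$\gamma\ge\tfrac54\sigma-\tfrac12\delta>0,\qquad\text{so}\qquad\delta+\gamma>\delta+\tfrac12\gamma\ge\tfrac34\delta+\tfrac58\sigma>\sigma .$$
The point is interior to $\mathcal T_n$, so $1/q+1/\tilde q<1$. Both pairs are acceptable, since $1/q<n\sigma$ and $n(\frac12-\frac1{\tilde r})=n\sigma+1-\delta>1$. Theorem 2(ii) applies. ∎
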